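\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\title[K-stability of complete intersections]{On the K-stability of smooth Fano complete intersections of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fano manifold, K\"ahler-Einstein metric, K-stability, complete intersection}
\subjclass[2020]{14J45, 32Q20, 53C25}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{exam}[defi]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tw}{\tilde w}
\DeclareMathOperator{\cv}{cv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
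\DeclareMathOperator{\inn}{in}

\begin{document}
\begin{abstract}
Every smooth Fano complete intersection in a projective space is expected to carry a K\"ahler-Einstein metric. In this paper, we prove this whenever the dimension is large compared with the codimension, with no condition on the degrees, the Fano index or the equations. In each codimension, this leaves only finitely many deformation families. The proof extends a destabilizing valuation to the ambient space and compares two estimates for its deficit in the K-semistability inequality of projective space.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a Fano manifold of dimension $n$, and consider the equation
\[
{\rm Ric}(\omega)-\omega=L_V\omega
\]
for a K\"ahler form $\omega\in c_1(M)$ and a holomorphic vector field $V$. Its solutions are the K\"ahler-Ricci solitons, and those with $V=0$ are the K\"ahler-Einstein metrics. Solvability is equivalent to K-polystability \cite{CDS15,Tia15,BN14,DS16}. This is a condition on the sign of the (modified) Futaki invariant \cite{TZ02} of the central fibers of all special degenerations of $M$.

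For complete intersections, Lu \cite{Lu99} computed the Futaki invariant and Takahashi \cite{Tak16} computed the modified one. Their formulas apply to a degeneration whose central fiber is a complete intersection in the same projective space. Not every degeneration has this form (cf. Example \ref{ex:cubic}), so the formulas do not decide whether a given $M$ is stable. A folklore conjecture says that every smooth Fano complete intersection, other than a projective space or a quadric, is K-stable (cf. \cite[Conjectures 1.1 and 1.2]{CDG26} and \cite[Problem 6]{XZ26}). Our main result is:

\begin{theo}\label{main}
For every $s\ge1$ there is an integer $n_0(s)$ with the following property. Let $M\subset\C P^{n+s}$ be a smooth Fano complete intersection of hypersurfaces of degrees $d_1,\dots,d_s\ge2$, with $n\ge n_0(s)$. Then $M$ admits a K\"ahler-Einstein metric. Moreover, $M$ is K-stable unless it is a quadric hypersurface.
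\end{theo}

The number $n_0(s)$ does not depend on the degrees, so every Fano index $r=n+s+1-\sum d_i$ is allowed. Since each dimension has only finitely many Fano multidegrees, we obtain:

\begin{coro}
In each codimension, the conjecture holds outside finitely many deformation families.
\end{coro}

The proof is by contradiction. We do not make $n_0(s)$ explicit, and we do not settle the remaining families.

For hypersurfaces, the conjecture was proved by Fujita \cite{Fuj19b} for $r=1$, and by Abban-Zhuang \cite{AZ22,AZ23} for $r=2$ and for $n\ge r^3$. Recently, Liu-Xu \cite{LX26} treated quartics and the range $n\le2d_1$; their paper also describes the work of Kong-Shen-Zhao-Zhao and Pan-Wu on cubics. In higher codimension, Campo-DeVleming-Duarte Guerreiro \cite{CDG26} showed that a general member of each family is K-stable. K-stability of all smooth members was known for two quadrics \cite{AGP06} and in several cases of index one \cite{Zhu20,AZ23,Hu26}. We use one of these results: $M$ is K-stable if $r=1$ and $n\ge10s$ \cite[Theorem 1.3]{Zhu20}.

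Here is the idea of the proof. We extend a destabilizing valuation to the ambient space, giving the equations the least possible weights. These weights exceed their expected values by numbers $g_i\ge0$. The extension has a deficit $D\ge0$ in the K-semistability inequality of projective space, and the destabilizing property gives $D\le\sum(1-1/d_i)g_i$. On the other hand, a Wronskian calculation shows that the Taylor coefficient of order $j$ of the $i$-th equation contributes almost $g_i/(j(j-1))$ to $D$. Since
\[
\sum_{j=2}^{d}\frac1{j(j-1)}=1-\frac1d,
\]
these contributions exhaust the deficit, and the extension has almost no other nonlinearity. This allows us to lower one of the weights, which is a contradiction.

Several ingredients are adapted from earlier work. The truncated Taylor expansions in \S4 are Pukhlikov's hypertangent divisors \cite{Puk98}. The tangent lattices of \S2 are a form of Temkin's K\"ahler seminorm \cite{Tem16}. Lemma \ref{cone} rests on the link between discrepancies and arc spaces \cite{ELM04}, and Lemma \ref{mult} is a variant of the inequality of \cite{dFEM04}. Restriction to the diagonal in \S5 goes back to Birch \cite{Bir62}, and the diagonalization in \S6 to Brauer \cite{Bra45}. For linear one-parameter subgroups, bounds on the weights of the equations are due to Benoist \cite{Ben14}.

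In \S2, we recall the valuative criterion and prove three general inequalities. In \S3, we construct the extension, and in \S4, we bound its deficit from below. In \S5, we use the smoothness of $M$ to control the Taylor coefficients of the equations. Theorem \ref{main} is proved in \S6, and \S7 contains examples.

\section{Preliminaries}
\subsection{K-stability}
Let $M$ be a smooth Fano complete intersection defined by forms $F_1,\dots,F_s\in\C[z_1,\dots,z_N]$ of degrees $d_1\ge\dots\ge d_s\ge2$. We put
\[
N=n+s+1,\qquad e=\sum(d_i-1),\qquad r=n+1-e,\qquad R=\C[z]/(F_1,\dots,F_s).
\]
Valuations on graded rings are $\Q$-valued, trivial on $\C$, and graded: the value of an element is the least value of its homogeneous parts. For such a valuation $w$, let $S(w)$ be the limit of $1/k$ times the average weight on the degree $k$ part of the associated graded ring. A prime divisor $E$ over $M$ defines a valuation $w={\rm ord}_E\ge0$ on $R$, and some linear form has weight $0$. We write $A(w)>0$ for the log discrepancy of $E$.

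\begin{prop}\label{special}
If $M$ is not K-stable, then there is a prime divisor $E$ over $M$ such that $w={\rm ord}_E$ satisfies $A(w)\le rS(w)$ and $\gr_wR$ is a finitely generated normal domain.
\end{prop}
\begin{proof}
By \cite{LX14}, there is a nontrivial special test configuration with nonpositive Futaki invariant. By \cite{BHJ17,Fuj19a}, it is given by the Rees algebra of some $w={\rm ord}_E$ on a Veronese subring of $R$, and its Futaki invariant is a positive multiple of $A(w)-rS(w)$. The central fiber of the spectrum of this algebra is a cone over a klt Fano variety, so the total space and the central fiber form a plt pair. The Rees algebra of $R$ defines a normal cyclic cover of it. This cover is \'etale in codimension one, because the covering group acts faithfully on the domain $\gr_wR$. Hence the pair upstairs is plt, and $\gr_wR$ is normal.
\end{proof}

\subsection{Tangent lattices}
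Let $K_0=\bigcup_q\C(t^{1/q})$, with the valuation $v(t)=1$. Let $\Omega$ be an algebraic closure of $K_0(u_1,u_2,\dots)$, with an extension $v$ of the Gauss valuation, and let $(\cO,\fm)$ be its valuation ring. All exponents of $t$ are rational. For a vector or a polynomial, $v$ denotes the least valuation of a coefficient.

A {\it lattice} $L\subset\Omega^m$ is a free $\cO$-module of rank $m$. We write $L^*$ for its dual and $\cv(L)$ for the valuation of the determinant of a basis. If $L'\subset L$ and $L/L'\simeq\bigoplus\cO/t^{a_i}$, the $a_i$ are the {\it elementary divisors} of $L'$ in $L$, and $[L:L']=\sum a_i$. We allow $a_i=\infty$. If $L$ is not specified, it is $\cO^m$.

The letter $K$ always denotes a finitely generated extension of $K_0$ in $\Omega$. For $p\in\Omega^m$, the extension $K(p)/K$ has a transcendence basis $(\xi_i)$ in $\cO$ whose residues are algebraically independent over the residue field of $K$. The residue characteristic is zero, so the derivations $\partial/\partial\xi_i$ do not decrease $v$. They form an $\cO$-basis of the $K$-derivations $K(p)\to\Omega$ with this property. We define
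\[
T(p/K)=\sum_i\cO\,\frac{\partial p}{\partial\xi_i}\subset\Omega^m .
\]
Taylor expansion in the $\xi_i$ gives a formal parametrization centered at $p$, whose linear part spans $T(p/K)$. If $G\in K[z]$ and $v(G(p))\ge b$, then all Taylor coefficients of $G$ in this parametrization lie in $t^b\cO$.

A {\it generic} element of a lattice is one whose coordinates in a basis have residues that are algebraically independent over everything chosen before. The description by derivations gives the following rules.
\begin{itemize}
\item[(T1)] If $G\in K[z]$ and $v(G(p))\ge b$, then $dG_p(T(p/K))\subset t^b\cO$.
\item[(T2)] The sequence $0\to T(q/K(p))\to T((p,q)/K)\to T(p/K)\to0$ is exact.
\item[(T3)] If $a\in\Omega^k$, then $T(p/K)/T(p/K(a))$ is generated by $k$ elements. So, for $p\in\cO^m$, the $i$-th smallest elementary divisor of $T(p/K(a))$ is at most the $(i+k)$-th smallest one of $T(p/K)$.
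\item[(T4)] If $a\in\cO^k$, $B\ge0$ and $a'=a+t^Bu$ with $u\in\cO^k$ generic, then $[T(p/K):T(p/K(a'))]\le kB$.
\end{itemize}
For (T4), note that a derivation with $\partial a\in t^B\cO^k$ can be extended to $u$ so that it kills $a'$. Replacing $a$ by $a'$ and $K$ by $K(a')$ will be called {\it freezing} $a$.

\subsection{Three inequalities}
\begin{lemm}\label{cone}
Let $L\subset\Omega^m$ be a lattice and $L'\subset L$ a finitely generated submodule, both defined over $K$. Let $G_i\in K[z]$ be finitely many polynomials of degree at most $\delta_i$, where $\delta_i\ge1$. Let $G_i^0$ be the part of degree $\delta_i$, and let $b_i\ge0$. Suppose that $p\in\Omega^m$ satisfies
\[
v(G_i(p))\ge0,\qquad a:=[L:L\cap T(p/K)]<\infty .
\]
Then there is $p'\in L'$ with $v(G^0_i(p'))\ge b_i$ and $[L':T(p'/K)]\le a+\sum b_i$.
\end{lemm}
\begin{proof}
Let $p_0$ be the sum of $p$ and a generic element of $L$. Then $T(p/K(p_0))=L\cap T(p/K)$. The conclusion over $K(p_0)$ implies the conclusion over $K$. So, after translating by $p_0$, we may assume that $p\in L$.

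Let $\kappa$ be an algebraic closure of the residue field of $K$. For $q$ sufficiently divisible, the data are defined over $\kappa((\pi))$, where $\pi=t^{1/q}$. The $\kappa[[\pi]]$-points of $L$ with $v(G_i)\ge0$ form a closed cylinder $Z$. The valuation defined by $p$ is the order along the special fiber of a smooth birational model of $L$, on which the $G_i$ are regular and the Jacobian has order $qa$. By the change of variables formula (cf. \cite{ELM04,Seb04}), ${\rm codim}\,Z\le qa$.

View $Z$ in a jet space of $L$ of high order, which is a $\kappa$-vector space. It is defined there by the coefficients of the negative powers of $\pi$ in the $G_i$. Its asymptotic cone has the same dimension and satisfies $v(G_i^0)\ge0$. Intersect this cone with the linear subspace given by $L'$, and impose the $q\sum b_i$ further homogeneous equations $v(G_i^0)\ge b_i$. All these sets contain the origin. So the resulting cylinder in $L'$ has codimension at most $q(a+\sum b_i)$.

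Finally, take a log resolution of the ideals defining this cylinder. Every section lifts through the smooth locus of the special fiber. By the same formula, some component of that locus satisfies the inequalities and has Jacobian order at most $q(a+\sum b_i)$. Its valuation defines $p'$.
\end{proof}

\begin{lemm}\label{add}
Let $p\in\Omega^m$, and suppose that $T=T(p/K)$ is a lattice.\\
(1) If $f_1,\dots,f_P$ is a basis of the forms of degree $k$ over $K$, and $\det(f_i)$ is taken with respect to the monomials, then
\[
\sum v(f_i(p))\le v(\det(f_i))+\frac{kP}{m}\cv(T).
\]
(2) Let $G_1,\dots,G_m\in K[z]$ be integral forms of degree $d\ge1$ whose reductions have no common zero except $0$. Then $\sum v(G_i(p))\le d\cv(T)$.
\end{lemm}
\begin{proof}
(1) Multiplying $p$ by a generic unit replaces $T$ by $T+\cO p$, in which $p$ is primitive by (T1). So we may take $p$ as the first vector of a basis of $T$. Let $f$ be in the $\cO$-span of the forms $f_i/f_i(p)$. It has integral Taylor coefficients in the parametrization at $p$, so its lowest order term at $p$ is integral on $T$. Filtering by the order at $p$, we see that the determinant of the $f_i/f_i(p)$ is integral with respect to the monomials in the coordinates of $T$. This is the assertion.

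(2) The ring $\cO[z]$ is a graded free module over $\cO[G_1,\dots,G_m]$. Apply (1) to the resulting basis, whose determinant is a unit, and let $k\to\infty$.
\end{proof}

\begin{lemm}\label{mult}
Let $p\in\cO^m$, and let $u_1\le u_2\le\cdots$ be the elementary divisors of $T(p/K)$, continued by $\infty$. Consider integral polynomials $G\in K[z]$ of degree at most $d$, with $v(G(p))\ge\beta>0$. If the common zero set of their reductions has dimension at most $k$, then
\[
(\beta/d)^m\le(m+1)\prod_{i=1}^m\min(u_{i+k},\beta).
\]
\end{lemm}
\begin{proof}
Choose $k$ general linear forms $\ell$ over $\C$, and adjoin the values $\ell(p)$ to $K$. Let $I\subset\cO[z]$ be generated by the $G$ and the $\ell-\ell(p)$. The reduction of $p$ is an isolated zero of the reduction $\bar I$. By B\'ezout's theorem, the local colength of $\bar I^a$ is at most $d^m\binom{a+m-1}{m}$.

Add $t^\beta$ times $m$ new variables to the parametrization at $p$. Its linear part now spans a lattice with elementary divisors $u_i'\le\min(u_{i+k},\beta)$, by (T3). The Taylor coefficients of elements of $I^a$ lie in $t^{a\beta}\cO$. Filtering by the order at $p$, we find that the module $\cO[z]/(I^a+(t^{a\beta})+(z-p)^l)$ has length at least $\sum_{|\alpha|<l}(a\beta-\alpha\cdot u')_+$. By Nakayama's lemma, its length is at most $a\beta\, d^m\binom{a+m-1}{m}$. Letting $l\to\infty$ and comparing the sum with an integral gives
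\[
\frac{(a\beta)^{m+1}}{(m+1)!\prod u'_i}\le a\beta\, d^m\binom{a+m-1}{m}.
\]
Now let $a\to\infty$.
\end{proof}

\section{The extension of the valuation}
Let $w$ be a positive rational multiple of a valuation given by Proposition \ref{special}. Choose coordinates in which $w$ is diagonal on linear forms, and put
\[
\omega_i=w(z_i),\qquad \partial_i=t^{\omega_i}\frac{\partial}{\partial z_i},\qquad\Lambda=\bigoplus\cO\partial_i\subset\cO^N.
\]
Let $R^{(k)}=\C[z]/(F_{k+1},\dots,F_s)$, so that $R^{(0)}=R$ and $R^{(s)}=\C[z]$. For $1\le k\le s$, fix a set $I_k$ of $s-k+1$ indices which minimizes
\[
w\big(\det(\partial F_j/\partial z_i)_{i\in I,\,j\ge k}\big)+\sum_{i\in I}\omega_i .
\]
Let $\delta_k$ be the rational vector field spanned by the $\partial/\partial z_i$ with $i\in I_k$ such that $\delta_kF_k=1$ and $\delta_kF_j=0$ for $j>k$. Starting from $w_0=w$, we construct valuations $w_k$ on $R^{(k)}$ for which $B_k=\gr_{w_k}R^{(k)}$ is finitely generated and normal.

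\begin{defi}
An {\it extension of $w_{k-1}$ of weight $\nu$} is a valuation $w_k$ on $R^{(k)}$ whose quotient filtration on $R^{(k-1)}$ is that of $w_{k-1}$, and which satisfies
\begin{equation}\label{integral}
w_k(F_k)=\nu,\qquad w_k(\delta_kf)\ge w_k(f)-\nu\quad\text{for all }f\in R^{(k)}.
\end{equation}
\end{defi}

In this case $B_k/(\inn F_k)=B_{k-1}$. Hence $B_k$ is finitely generated, normal, and free over $\C[\inn F_k]$. Moreover, $\delta_k$ induces a derivation $\bar\delta_k$ of weight $-\nu$ on the fraction field of $B_k$, with $\bar\delta_k(\inn F_k)=1$.

\begin{lemm}\label{minimal}
Let $\nu^0>0$ be rational. Among the weights $\nu\ge\nu^0$ of extensions there is a least one. If it is larger than $\nu^0$, then $\bar\delta_k$ does not preserve $B_k$ for any extension of this weight.
\end{lemm}
\begin{proof}
Fix homogeneous elements of $R^{(k-1)}$, of weights $\rho_a$, whose initial forms are minimal generators of $B_{k-1}$. Order the monomials in them first by degree, then with smaller weight counting as larger, then lexicographically. Given homogeneous lifts $U_a\in R^{(k)}$, the products $U^\beta F_k^i$, with $U^\beta$ a standard monomial for $B_{k-1}$, form a basis of $R^{(k)}$. Let $w_{U,\nu}$ be the filtration which is diagonal in this basis, with weights $\beta\cdot\rho+i\nu$. Every extension has this form.

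Let $H$ be the minor indexed by $I_k$. We claim that $w_{U,\nu}$ is an extension if and only if
\begin{equation}\label{finite}
w_{U,\nu}(U^\alpha)\ge\alpha\cdot\rho,\qquad w_{U,\nu}(H\delta_kU_a)\ge w_{U,\nu}(H)+\rho_a-\nu
\end{equation}
for all $a$ and for the finitely many minimal nonstandard monomials $U^\alpha$. Indeed, by straightening, the first inequalities make the filtration multiplicative. In the graded ring, $\inn F_k$ is then a nonzerodivisor with quotient $B_{k-1}$, so this ring is a domain. The second inequalities give \eqref{integral} by the Leibniz rule.

The conditions \eqref{finite} hold for large $\nu$. Each value of $w_{U,\nu}$ in them is a minimum of affine functions of $\nu$, taken from a finite list independent of $U$. So the possible weights are the rational points of a finite union of closed rational intervals. This proves the first statement.

Suppose that $\bar\delta_k$ preserves $B_k$. It lowers the degree, so it is locally nilpotent. The operator $\sum_i(-\inn F_k)^i\bar\delta_k^{\,i}/i!$ projects $B_k$ onto $\ker\bar\delta_k$. Thus we can change the $U_a$ by multiples of $F_k$ so that $\bar\delta_k(\inn U_a)=0$. The second inequalities in \eqref{finite} are then strict. In the expansion of $U^\alpha$, every term containing $F_k$ has weight strictly larger than $\alpha\cdot\rho$. Hence \eqref{finite} still holds for slightly smaller $\nu$.
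\end{proof}

Given rational numbers $\nu_k^0>0$, to be chosen in \S5, we apply Lemma \ref{minimal} for $k=1,\dots,s$ in turn. We obtain least weights $\nu_k\ge\nu^0_k$ and a valuation $\tw=w_s$ on $\C[z]$. After adding to $F_k$ an element of $(F_{k+1},\dots,F_s)$, we may assume that $\tw(F_k)=\nu_k$. This changes neither $R^{(k)}$ nor $\delta_k$ on it.

Put $Y_k=\Spec B_k$ and $Y=Y_s$. The map $(\inn F_i):Y\to\C^s$ is flat. Its nonsmooth locus is a cone which meets $Y_0$ in codimension at least two. Hence it meets every $Y_k$ in codimension at least two.

Let $\cA\subset\Omega[z]$ be the $\cO$-span of the elements $t^{-\tw(f)}f$ with $f\in\C[z]$, and put $y_i=t^{-\nu_i}F_i\in\cA$. The special fiber of $\Spec\cA$ is the base change of $Y$ to $\cO/\fm$. We extend $\tw$ to $\Omega[z]$ by $\tw(f)=\max\{b:f\in t^b\cA\}$.

\begin{defi}
A point $x\in\Omega^N$ is {\it good} if $\cA(x)\subset\cO$ and the resulting point of $Y$ is a smooth point of $Y\to\C^s$. A {\it chart} at $x$ is a system of \'etale coordinates $\zeta_1,\dots,\zeta_N\in\cA$ on $\Spec\cA$ which vanish at $x$. We write $L_x\subset\Lambda$ for the lattice whose dual is spanned by the $df_x$ with $f\in\cA$.
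\end{defi}

The $dy_i$ are part of a basis of $L_x^*$. A chart gives a map $\cA\to\cO[[\zeta]]$, which is injective modulo $\fm$ because $Y$ is integral. So $\tw$ is the Gauss valuation in every chart.

The valuation $w_k$, extended to $K_0\otimes R^{(k)}$ by $t^bf\mapsto b+w_k(f)$ and taking minima, defines a good point $x_k$ over the generic point of $Y_k$. It satisfies
\[
v(x_k)=0,\qquad T(x_k/K_0)=L_{x_k}\cap\ker(dy_{k+1},\dots,dy_s).
\]

Since $Y$ is integral, there is a number $A$ such that $t^{-A}dz_1\wedge\dots\wedge dz_N$ generates the relative canonical sheaf on the smooth locus of $\Spec\cA$. Its residue along $y=0$ is a generator for the Rees model of $R$. By the definition of the log discrepancy, $t^{-A(w)}dz/dF$ is such a generator. Therefore
\[
\cv(L_x)=A=A(w)+\sum\nu_i\qquad\text{for every good point }x.
\]
Since $B_s$ is free over $\C[\inn F_1,\dots,\inn F_s]$ with quotient $B_0$, we also have $NS(\tw)=(n+1)S(w)+\sum\nu_i/d_i$. We define
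\[
\tau=A(w)/r,\qquad g_i=\nu_i-d_i\tau,\qquad D=A-NS(\tw),
\]
and call $D$ the {\it deficit}. As $S(w)\ge\tau$, we obtain $A=N\tau+\sum g_i$ and
\begin{equation}\label{upper}
D=\sum_{i=1}^s\Big(1-\frac1{d_i}\Big)g_i-(n+1)(S(w)-\tau)\le\sum_{i=1}^s\Big(1-\frac1{d_i}\Big)g_i .
\end{equation}

\section{The estimates of the deficit $D$}
Let $W_k$ be the total weight of $\tw$ on the polynomials of degree at most $k$, and put $\lambda_k=\frac{k}{N+1}\binom{N+k}{N}$. Then $W_k/\lambda_k\to NS(\tw)$.

Fix a chart at a good point $x$, and use the affine coordinates $h_a=(d\zeta_a)_x(z-x)$. Fix $\sigma\ge1$ and integers $2\le J_a\le J$ for $a\le\sigma$. For $a\le\sigma$, let $\zeta_{a,j}$ be the part of degree $j$ of $\zeta_a$ as a polynomial in $h$. Let $q_{a,j}$ be its restriction to $h_1=\dots=h_\sigma=0$. For $2\le j\le J$, we write $q_j$ for the column of the forms $q_{a,j}$ with $J_a\ge j$.

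Suppose that distinct variables $h_{(a,j)}$, for $a\le\sigma$ and $2\le j\le J_a$, have been chosen among $h_{\sigma+1},\dots,h_N$. Let $V_j$ be the square matrix whose columns are the coefficients of the monomials $h_{(a,j)}^j$ in $q_j$. We call this choice {\it triangular} if the $V_j$ are invertible and there are real weights $\mu$ on the variables with the following property: in each form
\[
Q_{a,j}=(V_j^{-1}q_j)_a,
\]
the monomial $h_{(a,j)}^j$ is the unique term $ch^\alpha$ that minimizes $v(c)+\mu\cdot\alpha$.

\begin{prop}\label{wronskian}
There is $c_\sigma>0$, depending only on $\sigma$, such that the following holds when $N$ is large in terms of $\sigma$ and $J$. For a triangular choice and any nonzero $\ell=\sum_{a\le\sigma}\ell_ah_a$,
\[
D\ge\sum_{j=2}^J\frac{-v(\det V_j)}{j(j-1)}+c_\sigma\Big(v\big(\textstyle\sum\ell_aq_{a,2}\big)-\tw(\ell)\Big),
\]
and the last term is nonnegative.
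\end{prop}
\begin{proof}
Give $\zeta_a$ the order $J_a+\frac12$ for $a\le\sigma$, and the order $1$ for $a>\sigma$. For $\rho\ge0$, let $v_\rho(\sum c_\alpha\zeta^\alpha)$ be the minimum of $v(c_\alpha)+\rho\,{\rm order}(\zeta^\alpha)$. Expand the monomials in $z$ of degree at most $k$ in the chart, and let $\Phi_k(\rho)$ be the value of $v_\rho$ on their exterior product. The function $\Phi_k$ is concave and piecewise linear, and $\Phi_k(0)\ge W_k$. For large $\rho$, it has the form $\iota_k+\rho\,\Phi_k'(\infty)$. Hence
\begin{equation}\label{concave}
W_k\le \iota_k-\int_0^\infty\big(\Phi_k'(\rho)-\Phi_k'(\infty)\big)\,d\rho .
\end{equation}

{\it Step 1: the intercept $\iota_k$.} Put $p_{a,j}=\zeta_{a,1}+\dots+\zeta_{a,j}$ for $1\le j\le J_a$. Then $p_{a,1}=h_a$. For $j\ge2$, the top degree part of $p_{a,j}$ is $q_{a,j}$ modulo $(h_1,\dots,h_\sigma)$. The part of lowest order of $p_{a,j}$ in the chart is $-q_{a,j+1}(\zeta)$ if $j<J_a$, and is $\zeta_a$ if $j=J_a$.

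Let $\mathcal E$ be the set of monomials in $h_{\sigma+1},\dots,h_N$ in which each $h_{(a,j)}$ has exponent less than $j$. By triangularity, the products $Q^\beta m$ with $m\in\mathcal E$ have distinct dominant monomials with unit coefficients, and every monomial occurs. So any finite set of these products has a maximal minor which is a unit. In each degree, they form a basis with unit determinant.

Consider the products $p^\beta m$ of degree at most $k$. Let $n_j$ be the total exponent in them of one generator of degree $j$, so that $n_j\sim\lambda_k/j$. Looking at top degree parts, we see that these products form a basis. Its determinant with respect to the monomials in $h$ has valuation $\sum n_jv(\det V_j)$. Their parts of lowest order are linearly independent, with an exterior product of valuation at most $\sum n_{j-1}v(\det V_j)$. Passing from $h$ to $z$ adds $\lambda_kA$. Therefore
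\begin{equation}\label{intercept}
\limsup_{k\to\infty}\frac{\iota_k}{\lambda_k}\le A+\sum_j\Big(\frac1{j-1}-\frac1j\Big)v(\det V_j).
\end{equation}

{\it Step 2: the integral.} For irrational $\rho$, all terms that compute $v_\rho(f)$ have the same order. We call it the $\rho$-order of $f$. The slope $\Phi'_k(\rho)$ is the sum of the $\rho$-orders in a $v_\rho$-orthogonal basis. Let $Z^\rho=(N+1)(o/k-1)$, where $o$ is the $\rho$-order of a random member of that basis. Define $Z^\infty$ in the same way from the orders of the $p^\beta m$. Then
\[
(\Phi'_k(\rho)-\Phi'_k(\infty))/\lambda_k=\mathbb EZ^\rho-\mathbb EZ^\infty .
\]

Up to finitely many multipliers, the $p^\beta m$ are the monomials in $N$ generators. As $k\to\infty$, the shares of the degree taken by these generators become uniformly distributed on a simplex. Letting then $N\to\infty$, the law of $Z^\infty$ and its moments converge to those of
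\[
Z=-X_0+\sum_{a\le\sigma}\Big(\sum_{j<J_a}\frac{X_{a,j}}j+\frac{X_{a,J_a}}{2J_a}\Big),
\]
where the $X$'s are independent exponential variables of mean one. The coefficients are at most $1$, and the sum of their squares is at most $1+2\sigma$. So, with $\bar Z=\mathbb EZ$ and a constant $C$ depending only on $\sigma$,
\[
\mathbb P(Z\ge\bar Z-C)\ge\tfrac12,\qquad\mathbb E(Z-\bar Z-y)_+\le C\exp(-3y/4)\quad(y\ge0).
\]

Let $\kappa=\kappa(\rho)$ be the $\rho$-order of $\ell$. Either $\kappa=2$ or $\kappa\ge\frac52$. If $f$ has degree at most $k-i$ and order at least $o$, then $\ell^if$ has $\rho$-order at least $o+\kappa i$. Taking $i=0$ gives $\mathbb P(Z^\rho\ge y)\ge\mathbb P(Z^\infty\ge y)$ for all $y$. Taking $i\sim bk/(N+1)$, with $b$ fixed, $N$ large and $k\to\infty$, gives
\[
\mathbb P\big(Z^\rho\ge\bar Z-C-1+(\kappa-1)b\big)\ge\tfrac14\exp(-b).
\]
We integrate the difference of the two tails over $y\ge\bar Z+\frac75b$ and obtain
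\[
\liminf_{k\to\infty}(\mathbb EZ^\rho-\mathbb EZ^\infty)\ge\tfrac14\exp(-b)\big((\kappa-\tfrac{12}5)b-C-1\big)-2C\exp(-\tfrac{21}{20}b).
\]
For a large $b$ depending only on $\sigma$, the right hand side is at least $c_\sigma\kappa$ whenever $\kappa\ge\frac52$. Finally, $v_\rho(\ell)-2\rho$ has derivative $\kappa(\rho)-2\ge0$, and it goes from $\tw(\ell)$ to $v(\sum\ell_aq_{a,2})$. The result follows from \eqref{concave}, \eqref{intercept} and Fatou's lemma.
\end{proof}

From now on, $N$ is large.

\begin{coro}\label{hull}
We have $D\ge0$. There is an absolute constant $C_0\in\mathbb N$ such that, with $\varepsilon=C_0D$, every good point $x$ satisfies $t^\varepsilon\Lambda\subset L_x$. For $f\in\cA$ and $j\ge1$, the Taylor coefficient of order $j$ of $f$ at $x$ lies in $t^{-(j-1)\varepsilon}{\rm Sym}^jL_x^*$.
\end{coro}
\begin{proof}
Any primitive element of $L_x^*$ is $d\zeta_1$ for some chart. Take $\sigma=1$ and $J=2$. After adding $\zeta_2^2$ to $\zeta_1$ if necessary, we have $v(q_{1,2})\le0$. After a linear change of $\zeta_2,\dots,\zeta_N$, this valuation is attained at $h_2^2$, and the choice $h_{(1,2)}=h_2$ is triangular. Proposition \ref{wronskian} gives
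\[
D\ge\min(\tfrac12,c_1)\,(-\tw(h_1))\ge0 .
\]
This proves the first two statements. The Taylor coefficients of $z$ in a chart lie in $\Lambda$. So $t^{-\varepsilon}h(t^\varepsilon\zeta)$ is an integral power series tangent to the identity. Its inverse is integral too, which gives the last statement.
\end{proof}

Next, we show that the lattices $L_x$ at two points nearly agree in most directions.

\begin{prop}\label{two}
There is an absolute constant $C$ such that, for good points $x,x'$ and $u>0$,
\[
[L_{x'}:L_{x'}\cap t^{-u}L_x]\le C(D+D^2/u).
\]
\end{prop}
\begin{proof}
Write $x'=x+c_0\xi$ with $\xi$ primitive in $\Lambda$. Choose coordinates $z=x+c\xi+\sum_{i<N}h_i\xi_i$ of determinant one in which the images of $L_x$ and $L_{x'}$ in $\Omega^N/\Omega\xi$ are $\bigoplus t^{a_i}\cO\xi_i$ and $\bigoplus t^{a'_i}\cO\xi_i$. Since both lattices lie in $\Lambda$, we have $\sum a_i\le A$ and $\sum a_i'\le A$.

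Let $f\in\cA$, and let $\sum f_\alpha(c)h^\alpha$ be its part of lowest degree in $h$. By Corollary \ref{hull}, a chart $\zeta$ at $x$ and its differential on $L_x$ are integral along $c\mapsto x+t^{2\varepsilon}c\,\xi$. We expand $f\in\cO[[\zeta]]$ around this formal curve. Its lowest order term is integral on $L_x$, that is,
\[
t^{\alpha\cdot a}f_\alpha(t^{2\varepsilon}c)\in\cO[c].
\]
In the same way, $t^{\alpha\cdot a'}f_\alpha(c_0+t^{2\varepsilon}c)\in\cO[c]$. Using the better of these two bounds for each $\alpha$, we get
\[
W_k\le\sum_{|\alpha|+i\le k}\big(\min(\alpha\cdot a,\alpha\cdot a')+2\varepsilon i\big).
\]
In the limit, $NS(\tw)\le A+2\varepsilon-\frac12\mathbb E|\sum(a_i-a'_i)X_i|$, with independent exponential variables $X_i$ of mean one. By symmetrization and Khintchine's inequality, $\sum(a_i-a_i')^2\le CD^2$.

The elements of $L_{x'}$ that lie in $t^{-u}L_x+\Omega\xi$ form a sublattice of index at most $\sum(|a_i-a_i'|-u)_+\le CD^2/u$. This sublattice is contained in $t^{-u}(L_x+\cO\xi)$, in which $t^{-u}L_x$ has index at most $\varepsilon$.
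\end{proof}

\section{The Taylor coefficients of the equations}
Suppose that the K-stability statement of Theorem \ref{main} fails for some $s$. Take a sequence of counterexamples with $n\to\infty$. By \cite[Theorem 1.3]{Zhu20}, we may assume that $r\ge2$. After passing to a subsequence, we are in one of two cases, and we choose $\nu^0_k$ accordingly:
\begin{itemize}
\item[] Case I: $e/n\to0$. We take $\nu^0_k=d_k\tau$.
\item[] Case II: $e/n$ is bounded away from zero. We take $\nu_k^0=3d_k\tau$.
\end{itemize}
In both cases $g_i\ge0$. The smoothness of $M$ enters as follows. The critical locus of a nonzero linear combination of equations of the same degree meets the cone over $M$ only at the origin. In particular, it has dimension at most $s$.

\begin{lemm}\label{smoothing}
Let $L\subset\cO^N$ be a lattice over $K$ with $F_i(L)\subset t^{d_i\tau'}\cO$ for all $i$. Let $F$ be a combination, with integral coefficients in $K$, of the equations of degree $d$, with nonzero reduction. Then there are integral linear forms $\ell_1,\dots,\ell_s\in t^{\tau'}L^*$ over $K$ such that the reduction of $F+\sum\ell_i^d$ is nonsingular.
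\end{lemm}
\begin{proof}
Write $L=\bigoplus t^{a_i}\cO\xi_i$, where $(\xi_i)$ is a basis of $\cO^N$. The reductions of the $\xi_i$ with $a_i<\tau'$ span a linear space contained in the cone over $M$. This space meets the critical locus of $\bar F$ only at $0$. So $s$ general combinations $\ell_1,\dots,\ell_s$ of the coordinates with $a_i\ge\tau'$ have no common zero on that locus except $0$. Now apply Bertini's theorem to the linear system spanned by $\bar F$ and the $\bar\ell_i^{\,d}$, and rescale the $\ell_i$.
\end{proof}

\begin{lemm}\label{nonzero}
Some $g_i$ is positive.
\end{lemm}
\begin{proof}
Otherwise $D=0$ by \eqref{upper}. By Corollary \ref{hull}, we have $L_x=\Lambda$, so $\sum\omega_i=N\tau$, and every monomial of $F_i$ has weight at least $d_i\tau$. The weights $\omega_i-\tau$ define a one-parameter subgroup of ${\rm SL}(N,\C)$. It is nontrivial because $\min\omega_i=0$.

If $d_1\ge3$, the proof of Lemma \ref{smoothing} gives a nonsingular form $F_1+\sum\ell_i^{d_1}$ over $\C$ of weight at least $d_1\tau$. This contradicts the GIT stability of smooth hypersurfaces of degree at least three \cite[Chapter 4, \S2]{MFK94}.

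If $d_1=2$, then $s\ge2$. Two general combinations of the $F_i$ define a smooth variety, so the discriminant of their pencil has $N$ distinct roots. Their parts of weight $2\tau$ have the same discriminant. Two such quadratic forms have a finite common stabilizer, but they are fixed by our one-parameter subgroup.
\end{proof}

We rescale $w$, and with it the whole construction, so that $\max g_i=1$. The symbols $O(1)$ and $o(1)$ now refer to $n\to\infty$. Their constants may depend on parameters which are fixed independently of $n$. We have $D=O(1)$. In Case II, we also have $n\tau=O(1)$ and $A=O(1)$, since $g_i\ge2d_i\tau$. We put
\[
\gamma_i=g_i\ \text{ in Case I},\qquad\gamma_i=\nu_i-d_iA(w)/n\ \text{ in Case II}.
\]
In both cases $g_i\le\gamma_i\le\frac32g_i$.

\begin{defi}
A good point $x$ is {\it admissible} if, for some $k$, we have $y_{k+1}(x)=\dots=y_s(x)=0$ and
\[
\big(L_x\cap\ker(dy_{k+1},\dots,dy_s)\big)/T(x/K_0)\simeq\cO/t^\rho\quad\text{with }\rho\le1.
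\]
\end{defi}
The points $x_0,\dots,x_s$ are admissible, with $\rho=0$.

\begin{lemm}\label{vertex}
In Case II, let $x$ be admissible with $v(x)<3\tau$. Then $v(x)\le2\tau$, and the sum of the $n$ smallest elementary divisors of $T(x/K_0)$ is at most $A(w)+e\,v(x)$.
\end{lemm}
\begin{proof}
Since $\nu_i>d_iv(x)$, the point $t^{-v(x)}x$ reduces to a nonzero point of the cone over $M$. So the least valuation of a maximal minor of $(\partial F_j/\partial z_i)(x)$ is $e\,v(x)$. It follows that the $n+1$ finite elementary divisors of $L_x\cap\ker dy$, which are nonnegative, have sum
\[
A-\sum\nu_i+e\,v(x)=A(w)+e\,v(x).
\]
The quotient of this module by its intersection with $T(x/K_0)$ is cyclic. This gives the second statement. By (T1), every elementary divisor of $T(x/K_0)$ is at least $v(x)$. Hence $(r-1)v(x)=(n-e)v(x)\le r\tau$.
\end{proof}

The next proposition says that the equations are nondegenerate at the expected scale.

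\begin{prop}\label{birch}
Fix $j\ge1$ and $0<\eta<1$. Suppose that $d_i\ge j$, and let
\[
Q=t^{\gamma_i-\eta}\Big(y_i+\sum_{l>i}a_ly_l\Big),\qquad a_l\in\Omega,\quad v(a_l)\ge-O(1).
\]
Then the following hold for large $n$.\\
(1) Let $j\ge2$, $x=x_s$, and let $Q_j(h)$ be the Taylor coefficient of order $j$ of $Q$ at $x$. There is no $h\in L_x$ with $[L_x:T(h/K_0(x,a))]=O(1)$ and $(dQ_j)_h\in L_x^*$.\\
(2) Let $j=1$, and let $x$ be admissible. In Case II, assume that $n\tau\to0$ and $v(x)<3\tau$. Then $dQ_x\notin\Lambda^*$.
\end{prop}
\begin{proof}
Assume the contrary along a subsequence. Put $d=d_i$ and $b=\nu_i-\gamma_i+\eta$. Then $t^bQ$ is the sum of $F_i$ and a combination of the later equations.

{\it Case I.} Here $b=d\tau+\eta$. By Corollary \ref{hull}, freezing $a$ at a large bounded precision preserves the assumptions. Let $L=L_{x'}$, where $x'$ is a copy of $x_s$ independent of all the data. Put $K=K_0(a,x')$ and $u=\eta/(4j)$. Let $F$ be the part of degree $d$ of $t^bQ$. We claim that there is a point $p$ with
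\begin{equation}\label{diag}
p\in t^{-u}L,\qquad\cv T(p/K)\le A+O(1),\qquad dF_p\in t^{d\tau+\eta/2}L^*.
\end{equation}

In the situation (2), add to $x$ a generic element of $t^B\Lambda$, with $B$ large and bounded. By Corollary \ref{hull}, we still have $dQ\in\Lambda^*\subset L^*$ at the new point. Its module $T(\cdot/K)$ is a sublattice of $L_x$ of bounded index. By Proposition \ref{two}, the intersection of this lattice with $t^{-u}L$ has index $Nu+O(1)$ in $t^{-u}L$. Lemma \ref{cone} gives \eqref{diag}.

In the situation (1), first apply Lemma \ref{cone} to $h$ over $K(x)$, with the submodule $L_x\cap t^uL$. We choose the numbers $b_i$ of that lemma so that the gradient lies in $(L_x+t^uL)^*$. By Proposition \ref{two}, we obtain a new $h$ with
\[
h\in t^uL,\qquad[t^uL:T(h/K(x))]=O(1),\qquad(dQ_j)_h\in t^{-u}L^*.
\]
By (T2) and Proposition \ref{two}, the intersection of $T((x,h)/K)$ with $t^{-u}L\oplus t^uL$ has index $Nu+O(1)$ in the latter. The components of $dQ_j$ are polynomials over $K$ in $(x,h)$, of degree at most $d-1$. On the subspace $h=t^{2u}x$, their parts of degree $d-1$ are the components of
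\[
\binom{d-1}{j-1}t^{2u(j-1)-b}\,dF_x.
\]
Lemma \ref{cone}, applied with the submodule $\{(z,t^{2u}z):z\in t^{-u}L\}$, gives \eqref{diag}.

We divide $F$ by its largest coefficient as a combination of the equations. This preserves \eqref{diag}, because the coefficient of $F_i$ was $1$. By Corollary \ref{hull}, Lemma \ref{smoothing} applies to $L$ with $\tau'=\tau-\varepsilon$. Its linear forms satisfy $v(\ell_l(p))\ge\tau-\varepsilon-u$. By Lemma \ref{cone} again, we can arrange that $v(\ell_l(p))\ge\tau+\varepsilon+\eta$, changing only the term $O(1)$ in \eqref{diag}. Then \eqref{diag} also holds for $F+\sum\ell_l^d$, whose reduction is nonsingular. Apply Lemma \ref{add} (2) to its partial derivatives in a basis of $\cO^N$ adapted to $L$. We get
\[
N(d\tau+\eta/2)-A\le(d-1)(A+O(1)).
\]
Since $A=N\tau+O(1)$, this says that $N\eta=O(d)$. But $d\le e+1=o(N)$.

{\it Case II.} Here $b=dA(w)/n+\eta$. Put $K=K_0(a)$. In $t^bQ$, we discard the equations of degree less than $j$ and divide by the largest remaining coefficient. We obtain an integral combination $P$ of the equations, with nonzero reduction $\bar P$, such that $t^{-b}P$ satisfies the same gradient condition as $Q$. The critical locus of the top degree part of $\bar P$ has dimension at most $s$.

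Lemma \ref{mult}, Lemma \ref{vertex}, (T3) and the inequality of arithmetic and geometric means have the following consequence. Consider integral polynomials over $K$ of degree at most $d'$, with valuation at least $\beta$ at $x$, where $0<\beta=O(1)$. If their reductions have a common zero set of bounded dimension, then
\begin{equation}\label{bezout}
n\beta/d'\le A(w)+e\,v(x)+o(1).
\end{equation}

In the situation (2), the right hand side is $o(1)$. The proof of Lemma \ref{vertex} at $x_0$, together with $L_{x_0}\subset\Lambda$, shows that $n+1$ of the $\omega_l$ are at most $A(w)=o(1)$. The corresponding partial derivatives of $P$ have valuation at least $\eta/2$ at $x$. Their reductions vanish on a set of dimension at most $2s$. Since $d\le n+1$, this contradicts \eqref{bezout}.

In the situation (1), we have $v(x)=0$ and $[\cO^N:L_x]=A=O(1)$. Fix a large integer $l$, and let $\Pi\subset\C^N$ be a subspace of dimension $l$. Let $G_1,\dots,G_l$ be the partial derivatives in $h$ of $P_j(z;h)|_{h\in\Pi}$, where $P_j$ is the Taylor coefficient of $P$ at $z$. By Lemma \ref{cone}, there is $h\in\Pi\otimes\cO$ with
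\[
v(G_m(x;h))\ge b\ \text{ for all }m,\qquad[\Pi\otimes\cO:T(h/K(x))]\le C,
\]
where $C$ does not depend on $l$ or $\Pi$.

Consider the forms of degree $2lj$ on $\Pi$ which are products of $l$ of the $G_m$ and a monomial. Let $\Theta(z)$ be a maximal minor of their coefficient matrix, of size $m_0=\dim{\rm Sym}^{2lj}\Pi^*$. Then $\deg\Theta\le m_0ld$, and Lemma \ref{add} (1) gives
\[
v(\Theta(x))\ge m_0l\,(b-2jC/l).
\]
If $\bar P_j(z;\cdot)|_\Pi$ is nonsingular, the $l$-th power of its Jacobian ideal contains all forms of degree $2lj$. So some $\bar\Theta(z)$ is nonzero.

Let $\Sigma$ be the common zero set of the $\bar\Theta$, for all $\Pi$. By Bertini's theorem, the critical locus of $\bar P_j(z;\cdot)$ has codimension less than $l$ for each $z\in\Sigma$. Thus $\{(z,h):d_h\bar P_j=0\}$ has dimension greater than $\dim\Sigma+N-l$. Its asymptotic cone meets the diagonal inside the critical locus of the top degree part of $\bar P$. Hence $\dim\Sigma<l+s$. Now \eqref{bezout} gives
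\[
b-2jC/l\le dA(w)/n+o(1),
\]
which is false for $l>4jC/\eta$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We keep the sequence and the notation of \S5.

\begin{lemm}\label{vector}
Let $x=x_s$, and let $Q$ be as in Proposition \ref{birch} (1). Let $P_1,\dots,P_m$ be a bounded number of forms on $L_x$, of positive degrees, whose coefficients have valuation at least $-O(1)$. For large $n$, there is $h\in L_x$ with $v(P_l(h))\ge0$ for all $l$, whose reduction avoids any given subspace of $L_x/\fm L_x$ of bounded dimension. If all $P_l$ have degree less than $j$, we can also require that $v(Q_j(h))<0$.
\end{lemm}
\begin{proof}
Let $K$ be a field of definition of all the data. The algebra generated over $\cO\cap K$ by the coordinates of $L_x$ and the $P_l$ is flat, and has a section at the origin. So its special fiber has a component of dimension $N$. A valuation centered on this component defines a point $h$ at which $N$ of these generators have algebraically independent residues. The reduction of $h$ has transcendence degree at least $N-m$, which gives the first statement. Moreover,
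\[
T(h/K)^*=L_x^*+\sum\cO\,(dP_l)_h,
\]
so $T(h/K)$ has bounded index in $L_x$.

Suppose that $v(Q_j(h))\ge0$. By (T1), $d(Q_j-\sum c_lP_l)_h\in L_x^*$ for some $c_l\in\cO$. Freeze $c$ at a large bounded precision and apply Lemma \ref{cone}. If $\deg P_l<j$ for all $l$, only $dQ_j$ survives. This contradicts Proposition \ref{birch} (1).
\end{proof}

\begin{prop}\label{pure}
In Case II, we have $n\tau\to0$. In both cases, $\gamma_i=g_i+o(1)$, and the sum of the $s+1$ largest elementary divisors of $L_{x_s}$ in $\Lambda$ is at most $\sum g_i+o(1)$.
\end{prop}
\begin{proof}
Put $x=x_s$ and $\sigma=2s+1$. Choose a chart with $\zeta_i=y_i-y_i(x)$ for $i\le s$, and write $\psi=(\zeta_1,\dots,\zeta_\sigma)$. We may assume that the span of $d\zeta_1,\dots,d\zeta_\sigma$ contains the coordinates belonging to the $s+1$ largest elementary divisors. Their sum is then at most $[d\psi(\Lambda):\cO^\sigma]$.

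Fix $J$ large and $\eta$ small. Take $J_i=\min(d_i,J)$ for $i\le s$, and $J_a=2$ for $s<a\le\sigma$. Let $\psi_j$ be the Taylor coefficients of $\psi$, and let $L'=L_x\cap\ker d\psi$.

{\it Step 1: a triangular choice.} Fix a large number $B$. We choose vectors in $L_x$ one at a time, with linearly independent reductions. We begin with generic vectors $\chi_1,\dots,\chi_\sigma\in L'$. The values $\psi_2(\chi_b)$ span the same $\cO$-module as $\psi_2(L')$.

Next, for $j=J,J-1,\dots,2$, we choose a vector $\xi_{i,j}$ for each $i\le s$ with $J_i\ge j$, in decreasing order of $i$. For $j'\le j$, expand $\psi_{j'}$ on the span of the new vector and the earlier ones. We require that every coefficient involving the new vector has valuation at least $B$, except for $\psi_j(\xi_{i,j})$ itself. These are boundedly many conditions of degree less than $j$ in $\xi_{i,j}$. Their coefficients are bounded by Corollary \ref{hull}.

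To choose $\xi_{i,j}$, take coefficients $a_l$, for $i<l\le s$ with $J_l\ge j$, such that $Q_j$ vanishes at the vectors $\xi_{l,j}$ already chosen. Lemma \ref{vector} gives $\xi_{i,j}$ with $v(Q_j(\xi_{i,j}))<0$. This step adds at most $-(\gamma_i-\eta)$ to the valuation of $\det(\zeta_{l',j}(\xi_{l,j}))$. In particular, by Cramer's rule, the $a_l$ in the next step satisfy $v(a_l)\ge-O(1)$.

Finally, for $s<a\le\sigma$, we choose $\xi_{a,2}$ satisfying the same conditions with $j=2$, and also $v(\psi_2(\xi_{a,2}))\ge B$.

We move all these vectors into $L'$, changing them by elements of $t^BL_x$. By a linear change of $\zeta_{\sigma+1},\dots,\zeta_N$, we make them coordinate vectors. Let $h_{(a,j)}$ be the coordinate belonging to $\xi_{a,j}$. For $s<a\le\sigma$, we add $\zeta_{(a,2)}^2$ to $\zeta_a$. The corresponding columns of $V_2$ are then unit vectors, up to errors of valuation $B-O(1)$. Thus
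\begin{equation}\label{dets}
-v(\det V_j)\ge\sum_{i\le s,\ J_i\ge j}(\gamma_i-\eta).
\end{equation}

Hence the coefficients of the forms $Q_{a,j}$ have valuation at least $-C$, with $C$ independent of $B$. Consider a term of $Q_{a,j}$, other than $h^j_{(a,j)}$, which involves only variables $h_{(a',j')}$ with $j'\ge j$. By construction, it has valuation at least $B-C$. Give $h_{(a,j)}$ the weight $\mu_j$ and all remaining variables the weight $\mu_1$, where $\mu_J=0$ and $\mu_{j-1}=j\mu_j+C+1$. If $B$ is large, these weights show that our choice is triangular.

{\it Step 2: comparison of the two bounds.} Put
\[
\theta=\sum\Big(1-\frac1{d_i}\Big)g_i-\sum\Big(1-\frac1{J_i}\Big)(\gamma_i-\eta)\le s\Big(\frac1J+\eta\Big)-\frac12\sum(\gamma_i-g_i).
\]
By Proposition \ref{wronskian}, \eqref{dets} and \eqref{upper}, we have $\theta\ge0$ for large $n$. Since $J$ and $\eta$ are arbitrary, $\gamma_i-g_i\to0$. In Case II, $\sum(\gamma_i-g_i)=\tau(e-1)\sum d_i/n$, so $n\tau\to0$.

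Any further gain in Proposition \ref{wronskian} is at most $\theta$. We use this three times. First,
\[
-v(\det V_2)\le\sum\gamma_i+2\theta .
\]
Second, write $q_2(\chi_b)$ as a combination of the columns of $V_2$. Suppose that the least valuation of a coefficient is $-\beta<0$. Replacing the corresponding vector $\xi_{a,2}$ by $\chi_b$ gives another triangular choice, and lowers $v(\det V_2)$ by $\beta$. So $\beta\le2\theta$. The unit vectors with index $a>s$ lie in $V_2\cO^\sigma$, and therefore
\[
q_2(L')\subset t^{-2\theta}V_2\cO^\sigma .
\]
Third, the last term of Proposition \ref{wronskian} gives $\tw(\ell)\ge v(\sum\ell_aq_{a,2})-\theta/c_\sigma$ for every $\ell$. Hence
\[
d\psi(\Lambda)\subset t^{-2\theta-\theta/c_\sigma}V_2\cO^\sigma .
\]
So $[d\psi(\Lambda):\cO^\sigma]\le\sum\gamma_i+C_s\theta$, where $C_s$ depends only on $s$. Now let $n\to\infty$, and then $J\to\infty$ and $\eta\to0$.
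\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a subsequence along which all $g_i$ converge. Let $k$ be the first index with a positive limit. Put $g=g_k\le1$ and $G=\sum_{i\ge k}g_i$, so that $G=\sum_i g_i+o(1)$. For large $n$ we have $\nu_k>\nu_k^0$; in Case II this follows from $n\tau\to0$. We will show that $\bar\delta_k$ preserves $B_k$, contrary to Lemma \ref{minimal}.

{\it Step 1: the Jacobian minors.} Write $\partial_I=\bigwedge_{i\in I}\partial_i$. By Proposition \ref{pure}, at $x=x_s$ we have
\begin{equation}\label{wedge}
\partial_I\in t^{-G-o(1)}\textstyle\bigwedge^{|I|}L_x\qquad(|I|\le s+1).
\end{equation}
This says that the determinants $\det(\partial_if_j)_{i\in I}$, with $f_j\in\cA$, lie in $t^{-G-o(1)}\cA$. So \eqref{wedge} holds at every good point.

Let $m_i(x)$ be the least valuation at $x$ of a maximal minor of the matrix $(\partial_ay_j)_{a\le N,\,j\ge i}$, and let $m_{s+1}=0$. Suppose that $x$ is admissible, with $v(x)<3\tau$ in Case II. We claim that
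\begin{equation}\label{minors}
m_i(x)\le m_{i+1}(x)-g_i+o(1)\ \text{ for all }i,\qquad\text{so}\qquad m_k(x)\le-G+o(1).
\end{equation}
We use descending induction on $i$. Choose the $a_l$ so that $dQ_x$ vanishes on the vectors $\partial_a$ of a minor which computes $m_{i+1}(x)$. By Cramer's rule, $v(a_l)\ge-O(1)$. Proposition \ref{birch} (2) gives one more vector $\partial_a$ with $v(dQ_x(\partial_a))<0$. Since $\eta$ is arbitrary, the claim follows.

{\it Step 2: comparison of vector fields.} For $|I|=s-k+1$, put $\Delta_I=\det(\partial_iy_j)_{i\in I,\,j\ge k}$. Let $\Pi_I$ be the contraction of $\partial_I$ with $dy_{k+1}\wedge\dots\wedge dy_s$, with the sign for which $\Pi_Iy_k=\Delta_I$. This is a polynomial vector field tangent to $\Spec R^{(k)}$, and
\[
\xi:=t^{\nu_k}\delta_k=\Pi_{I_k}/\Delta_{I_k}.
\]
By the choice of $I_k$ and \eqref{minors},
\[
v(\Delta_{I_k}(x_k))\le v(\Delta_{I_k}(x_0))=m_k(x_0)\le-G+o(1).
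\]
By \eqref{minors} and \eqref{wedge}, $m_{k+1}(x_k)\ge g-G-o(1)$. Hence $\xi\in t^{g-o(1)}\Lambda$ at $x_k$. Up to sign, $\Delta_I\xi-\Pi_I$ is the contraction of $\xi\wedge\partial_I$ with $dy_k\wedge\dots\wedge dy_s$. So \eqref{wedge} gives
\begin{equation}\label{close}
\Delta_I\xi-\Pi_I\in t^{g-G-o(1)}L_{x_k}\qquad\text{at }x_k .
\end{equation}

{\it Step 3: absence of poles.} Let $\pi=t^{1/q}$, with $q$ sufficiently divisible. Let $\mathcal B$ be the $\C[\pi]$-algebra generated by the elements $t^{-w_k(f)}f$ with $f\in R^{(k)}$, so that $\mathcal B/\pi=B_k$. Suppose that $\bar\delta_k$ does not preserve the normal ring $B_k$. Then for some $f\in\mathcal B$, the function $\phi=\xi f$ has a reduction with a pole along a prime divisor of $Y_k$. This reduction is defined because of \eqref{integral}.

Let $\mathcal S$ be the local ring of $\mathcal B$ at the generic point of that divisor. It is regular of dimension two, and $\pi$ is a regular parameter. By \eqref{wedge}, the elements $t^g$ and $t^{G+g/8}\Delta_I$ generate an ideal $\mathfrak a\subset\mathcal S$. By \eqref{close}, the polynomials $t^{G+g/8}\Pi_If$ lie in $\mathcal B$, and
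\[
\mathfrak a\,\phi\subset\mathcal S+t^g\mathcal S_{(\pi)} .
\]
Since the reduction of $\phi$ is not regular, $t^g/\pi\notin\mathfrak a$. By Skoda's theorem in dimension two \cite{Lip94}, the multiplier ideal of $\mathfrak a^2$ is contained in $\mathfrak a$. So there is a divisorial valuation $v$ over $\mathcal S$, normalized by $v(t)=1$, such that
\[
g+\rho\le2v(\mathfrak a)\le2g,\qquad\rho:=A_{\mathcal S}(v)-v(\pi)\ge0 .
\]
Here $A_{\mathcal S}$ denotes the log discrepancy over $\mathcal S$.

This valuation defines a point $x\in\Omega^N$. It is good, because $Y\to\C^s$ is smooth at the points of codimension at most one of $Y_k$. We can choose relative \'etale coordinates on $\Spec\mathcal B$ of which all but one have algebraically independent residues at $x$. So the quotient of $L_x\cap\ker(dy_{k+1},\dots,dy_s)$ by $T(x/K_0)$ is cyclic. Its length is the relative log discrepancy $\rho\le g\le1$. Thus $x$ is admissible.

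In Case II, join ${\rm ord}_\pi/q$ to $v$ by the segment in the valuative tree of $\mathcal S$, normalized by $v(t)=1$. Along it $\rho$ increases, so its divisorial points, which are dense, are admissible. The function $\min_iv(z_i)$ is continuous on the segment and starts at $0$. By Lemma \ref{vertex}, it takes no value in $(2\tau,3\tau)$. Hence $v(x)<3\tau$.

So \eqref{minors} applies to $x$ in both cases. But $v(\mathfrak a)\ge g/2$ gives $m_k(x)\ge-G+3g/8$, and $g$ is bounded away from zero. This contradiction shows that $\bar\delta_k$ preserves $B_k$, which in turn contradicts Lemma \ref{minimal}.

Therefore $M$ is K-stable for large $n$, unless it is a quadric. A K-stable Fano manifold admits a K\"ahler-Einstein metric \cite{CDS15,Tia15}, and a smooth quadric has a homogeneous one.
\end{proof}

\section{Examples}
In this section, we compute the deficit in two cases, and then list some families covered by Theorem \ref{main}. The equality in \eqref{upper} does not require $w$ to be destabilizing.

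\begin{exam}
Suppose that $\tw$ is the monomial valuation with weights $\omega_i$. Then $A=NS(\tw)=\sum\omega_i$, so $D=0$. The central fiber is the complete intersection defined by the $\inn F_i$. Let $\alpha_i$ be the weight of $\inn F_i$ under the traceless part of ${\rm diag}(\omega_i)$. Then \eqref{upper} becomes
\[
A(w)-rS(w)=-\sum_{i=1}^s\Big(1-\frac{r}{(n+1)d_i}\Big)\alpha_i .
\]
Up to normalization, this is the Futaki invariant computed in \cite{Lu99}, and the derivative at $V=0$ of the function computed in \cite{Tak16}. Thus $D$ is the correction to these formulas for a nonlinear degeneration.
\end{exam}

\begin{exam}\label{ex:cubic}
Let $n\ge4$, and let $M$ be the cubic defined by
\[
F=z_1^2z_2+z_1q+c+z_2^3,
\]
where $q$ and $c$ are general forms of degrees $2$ and $3$ in $z_3,\dots,z_{n+2}$. Let $w$ be the order of vanishing at $[1:0:\dots:0]$. The quadric $y=z_1z_2+q$ has weight $3$, and the central fiber is
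\[
\{z_1z_2+q=z_1y+c=0\}\subset\mathbb P(1^{n+2},2).
\]
There is an extension of weight $3$ with $Y=\{z_1z_2+q=0\}\times\C$. We find $A=n+3$ and $NS(\tw)=n+\frac52$, so $D=\frac12$. This is the contribution of the second order Taylor coefficient of $y$ in Proposition \ref{wronskian}.
\end{exam}

\begin{exam}
For all sufficiently large $n$, Theorem \ref{main} gives K\"ahler-Einstein metrics on every smooth $n$-dimensional variety of the following types: hypersurfaces of any degree $d\le n+1$; complete intersections of type $(2,d)$ with any $d\le n$; and intersections of three quadrics. The bound on $n$ does not depend on $d$.
\end{exam}

\end{document}
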